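\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.4in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Ergodic Translation Flows of Largest Spectral Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest spectral multiplicity of an ergodic translation
flow on a surface of genus $g\geq 2$ is exactly $g-1$.
\end{abstract}
\maketitle

\section{Introduction}

The multiplicity of the spectrum is one of the oldest invariants of a
measure preserving system. When it is finite throughout a class of
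systems, one wants to know how large it can be. We answer this question
for ergodic translation flows on surfaces of a given genus.

\smallskip The problem goes back to Oseledets \cite{Os}. He proved that
an ergodic exchange of $d$ intervals has multiplicity at most $d-1$, and
he found an interval exchange whose spectrum is not simple. Robinson
\cite{Rob} showed that every finite multiplicity occurs, and Ageev
\cite{Ag} determined which sets of values the multiplicity function can
take; see \cite{Dan,KT} for surveys. Such examples are exceptional, since
almost every interval exchange has simple spectrum \cite{V84}. The
Oseledets--Robinson examples of multiplicity $m$ are extensions by a
finite group with an irreducible representation of dimension $m$. This
group has more than $m^2$ elements, so the examples are far from the
upper bound.

Much more is known about one special multiplicity, that of the invariant
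functions. Katok \cite{Katok} used the intersection form to prove that a
minimal translation flow in genus $g$ has at most $g$ ergodic probability
measures, and Sataev \cite{Sat} showed that $g$ occurs. Bestvina, Chaika
and Hensel \cite{BCH} recently found the optimal number in every stratum
of laminations. Their examples are limits of high powers of Dehn twists
about multicurves with a prescribed intersection pattern.

\smallskip Examples with many ergodic measures say nothing about ergodic
flows, whose eigenvalues are all simple. There, multiplicity can only
come from the continuous spectrum, and the answer turns out to be
different. Throughout, flows preserve area and interval exchanges
preserve Lebesgue measure. \emph{Spectral multiplicity} means the
essential supremum of the multiplicity function of the Koopman
representation.

\begin{thm}\label{thm:main}
  Let $g\geq 2$. The spectral multiplicity of an ergodic translation flow
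  on a closed surface of genus $g$ is at most $g-1$.

  For every $g\geq 2$ there is an ergodic translation flow in genus $g$
  whose spectral multiplicity equals $g-1$.
\end{thm}

For interval exchanges we obtain the order of growth.

\begin{thm}\label{thm:iet}
  An ergodic exchange of $d\geq 3$ intervals has spectral multiplicity at
  most $\lfloor (d-1)/2\rfloor$. For every $m\geq 2$ there is a weakly
  mixing exchange of at most $4m+1$ intervals with spectral multiplicity
  exactly $m$.
\end{thm}

In particular, every ergodic translation flow in genus two has simple
spectrum, and so does every ergodic exchange of three or four intervals.

\subsubsection*{Outline of proof}

Both bounds come from running the strategy of \cite{BCH} with
coefficients twisted by a frequency.

For the upper bound, an eigenfunction $f$ of the vertical flow with
frequency $\theta$ gives a form $f\,dx$ which is closed for the twisted
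differential $d-i\theta\,dy\wedge{}$; see Forni \cite{Fo3}. Any two such
forms have zero wedge product. So they span an isotropic subspace of the
twisted cohomology, which has dimension $2g-2$ for all but countably many
$\theta$. This suggests the bound $g-1$, but the continuous spectrum has
no eigenfunctions. In Section~\ref{sec:upper} we replace them by a
solution of an operator equation, and replace isotropy by a monotonicity
formula.

Most of the work is in the lower bound. We approximate the flow by
periodic ones with $g-1$ cylinders of equal length, and pass from one to
the next by twisting. The transition is governed by an intersection matrix
in which each crossing is weighted by a phase. In \cite{BCH} the
intersection matrices are triangular, which keeps the cylinders apart in
the limit. We need the unweighted matrices to mix the cylinders, so that
the limit is ergodic. At the same time we need the weighted matrices to be
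multiples of unitary matrices, so that no multiplicity is lost.
Section~\ref{sec:curves} constructs curves with both properties in genus
$g$. The one handle not occupied by the cylinders is used to set the
phases. Section~\ref{sec:realise} passes to the limit.

\subsubsection*{Open questions}

\begin{ques}
  What is the largest spectral multiplicity of an ergodic exchange of $d$
  intervals? Theorem~\ref{thm:iet} places it between
  $\lfloor (d-1)/4\rfloor$ and $\lfloor (d-1)/2\rfloor$. We do not
  determine it for $d\geq 5$.
\end{ques}

\begin{ques}
  Which strata of genus $g$ contain an ergodic flow of multiplicity
  $g-1$? Our construction controls the genus but not the orders of the
  singularities.
\end{ques}

\begin{ques}
  Is the value $g-1$ attained by a weakly mixing flow? Our flows are
  suspensions of weakly mixing maps under a constant roof, so they have
  eigenfunctions.
\end{ques}

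\section{Upper Bounds}\label{sec:upper}

The goal of this section is the following statement, which does not
assume ergodicity.

\begin{thm}\label{thm:upper}
  The continuous part of the spectrum of a translation flow on a closed
  surface of genus $g$ has multiplicity at most $g-1$.
\end{thm}

We use two standard descriptions of the multiplicity of a unitary group
$(U_t)$. It is the least number of vectors whose orbits span a dense
subspace. It is also the supremum of those $k$ for which there are nonzero
vectors $f_1,\dots,f_k$ and a function $c$ with
\begin{equation}\label{eq:mult}
  \langle U_tf_i,f_j\rangle=\delta_{ij}\,c(t)\qquad\text{for all }t.
\end{equation}

The \emph{suspension} of an exchange $T$ of arcs of $\R/\Z$ is the
translation surface obtained from $\R/\Z\times[0,1]$ by gluing the top to
the bottom by $T$. If $T$ exchanges $d$ arcs, their endpoints give
$s\geq1$ points of the surface, and its genus $G$ satisfies
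\begin{equation}\label{eq:euler}
  s-d=2-2G.
\end{equation}
Extend functions on $\R/\Z$ to be constant on vertical segments. Their
correlations under the vertical flow interpolate linearly between their
correlations under $T$. So \eqref{eq:mult} passes from $T$ to the flow,
and by Wiener's lemma so does continuity of the spectral measure.

\begin{cor}\label{cor:upper}
  The upper bounds in Theorems~\ref{thm:main} and~\ref{thm:iet} hold.
\end{cor}

\begin{proof}
  The eigenvalues of an ergodic system are simple, so only the continuous
  part matters. For flows we apply Theorem~\ref{thm:upper} directly. For
  an exchange of $d$ intervals we apply it to the suspension, which has
  $G-1\leq (d-1)/2$ by \eqref{eq:euler}.
\end{proof}

We turn to the proof of Theorem~\ref{thm:upper}. Let $X$ be the surface
and $H=L^2(X)$, with inner product linear in the first variable. Let
$U_t=e^{itQ}$ be the Koopman group of the vertical flow. Let $V$ be the
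Sobolev space $W^{1,2}$ of the compact Riemann surface $X$. The inclusion
$V\subset H$ is compact. Since the $L^2$ norm of a $1$-form is conformally
invariant, the flat derivatives $\partial_x,\partial_y$ are bounded maps
$V\to H$. Put
\[ Z=\partial_x+i\partial_y:V\to H. \]
The operators $Z+\theta$ are the twisted Cauchy--Riemann operators studied
by Forni \cite{Fo1,Fo2}. We record what we need about them.

\begin{lemma}\label{lem:CR}
  The space $V$ lies in the domain of $Q$, and for $u,v\in V$ we have
  \begin{equation}\label{eq:stokes}
    \partial_yu=iQu,\qquad
    \langle\partial_xu,v\rangle=-\langle u,\partial_xv\rangle,\qquad
    \re\langle i\partial_yu,\partial_xu\rangle=0 .
  \end{equation}
  If $\theta\in\R$ is not an eigenvalue of $Q$, then $Z+\theta$ is
  injective and its image is closed of codimension $g-1$.
\end{lemma}

\begin{proof}
  The identities hold for smooth functions supported away from the cone
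  points; the last one says that $\int du\wedge d\bar u=0$. These
  functions are dense in $V$ because points have zero capacity, and $Q$ is
  closed. This proves \eqref{eq:stokes}.

  Identify $H$ with the $L^2$ forms of type $(0,1)$. Then $Z$ becomes
  $2\bar\partial$, which is Fredholm of index $1-g$. The same is true of
  its compact perturbation $Z+\theta$. Finally, \eqref{eq:stokes} gives
  \[ \|(Z+\theta)u\|^2=\|\partial_xu\|^2+\|(Q-\theta)u\|^2, \]
  which proves injectivity.
\end{proof}

The next lemma takes the place of isotropy. Its proof is a positive
commutator argument in the spirit of Putnam \cite{Put}.

\begin{lemma}\label{lem:monotone}
  Let $K\subset H$ be a closed invariant subspace on which $Q$ is bounded
  and has continuous spectrum. Suppose that $B:K\to V$ is a bounded
  operator with $ZBf+BQf=f$ for all $f\in K$. Then $K=0$.
\end{lemma}

\begin{proof}
  Fix $f\in K$ and put $f_t=U_tf$ and $u_t=Bf_t$. The path $u_t$ is smooth
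  and bounded in $V$, and $\dot u_t=iBQf_t$. So the hypothesis reads
  \[ f_t=\partial_xu_t+iw_t,\qquad\text{where } w_t=\partial_yu_t-\dot u_t. \]
  By \eqref{eq:stokes} we have
  \[ \langle w_t,f_t\rangle
     =-\langle u_t,iQf_t\rangle-\langle\dot u_t,f_t\rangle
     =-\frac{d}{dt}\langle u_t,f_t\rangle. \]
  The form $\langle iu,\partial_xv\rangle$ is Hermitian on $V$, so
  \eqref{eq:stokes} also gives
  \[ \re\langle iw_t,\partial_xu_t\rangle
     =-\re\langle i\dot u_t,\partial_xu_t\rangle
     =-\frac12\frac{d}{dt}\langle iu_t,\partial_xu_t\rangle. \]
  Now $\|w_t\|^2=\re\langle iw_t,f_t-\partial_xu_t\rangle$. Therefore
  \[ \|w_t\|^2=G'(t),\qquad\text{where }
     G(t)=\tfrac12\langle iu_t,\partial_xu_t\rangle
          -\re\langle iu_t,f_t\rangle. \]
  Thus $G$ is nondecreasing, and $|G(t)|\leq C\|u_t\|$ for a constant $C$.

  As a map to $H$ the operator $B$ is compact, and $f$ has continuous
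  spectral measure. By Wiener's lemma the averages of $\|u_t\|$ over
  $[0,R]$ and over $[-R,0]$ tend to $0$ as $R\to\infty$. So $G$ tends to
  $0$ along sequences going to $+\infty$ and to $-\infty$. It follows that
  $G=0$, and hence $w_t=0$.

  This means that $\dot u_t=iQu_t$, so $\|u_t\|$ is constant. As its
  averages tend to $0$, we get $u_t=0$. Thus $f=\partial_xu_0+iw_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
  Suppose $\theta\in\R$ is not an eigenvalue of $Q$. By Lemma~\ref{lem:CR}
  there are a subspace $N\subset H$ of dimension $g-1$ and bounded
  operators $R:H\to V$ and $R':H\to N$ with $(Z+\theta)R+R'=I$. Let $K_1$
  be the continuous part of the spectral subspace of
  $[\theta-\eta,\theta+\eta]$. For small $\eta>0$, the contraction
  principle gives a bounded operator $B:K_1\to V$ with
  $B=R\,(I-B(Q-\theta))$. Set $E=R'(I-B(Q-\theta)):K_1\to N$. Then
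  \[ ZB+BQ+E=I\qquad\text{on }K_1. \]
  Lemma~\ref{lem:monotone} applies to
  $K=\{f\in K_1: EU_tf=0\text{ for all }t\}$, so $K=0$. But $K$ is the
  orthogonal complement in $K_1$ of the orbit of $E^*N$. Hence $K_1$ is
  generated by $g-1$ vectors.

  Countably many such intervals cover the complement of the countable set
  of eigenvalues. The theorem follows.
\end{proof}

\section{Configurations of Curves}\label{sec:curves}

Fix $m\geq 2$, a closed oriented surface $S$ of genus $m+1$, and a simple
closed curve $\delta\subset S$, to be specified in Lemma~\ref{lem:start}.
All curves are oriented. We say that $\beta$ crosses $\alpha$
\emph{positively} if it passes from the right of $\alpha$ to the left at
every intersection point; disjoint curves are allowed. Each such point
contributes $+1$ to the intersection number $\alpha\cdot\beta$. We put
\[ \tau(\gamma)=\gamma\cdot\delta . \]
This will be the time it takes to travel along $\gamma$. The Dehn twist
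$D_\alpha$ acts on homology by $v\mapsto v+(\alpha\cdot v)\alpha$. For a
multicurve $c$, we write $D_c$ for the product of the twists about its
components.

\subsection{Models and frames}

Let $\pi$ be a permutation of $\{1,\dots,m\}$. Cut the torus $\R^2/\Z^2$
into $2m$ annuli by horizontal circles, oriented to the right, and remove
an open disk from each annulus. From bottom to top, call these disks
\[ \Delta_1^+,\ \Delta^-_{\pi(1)},\ \Delta_2^+,\ \Delta^-_{\pi(2)},\ \dots,\
   \Delta_m^+,\ \Delta^-_{\pi(m)}. \]
The two annuli containing $\Delta_i^+$ and $\Delta^-_{\pi(i)}$ form the
\emph{$i$-th band}. Glue $\partial\Delta_k^-$ to $\partial\Delta_k^+$ to get
a closed oriented surface of genus $m+1$, the \emph{model} $S_\pi$. The
glued circle is a curve $a_k$. We orient it so that a path which enters
$\Delta_k^-$ and emerges from $\Delta_k^+$ crosses it positively. Write
$a=a_1\cup\dots\cup a_m$.

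The horizontal circles and $a$ form a pants decomposition $P$. Let $e$ be
the circle at the bottom of the first band, and let $w$ be a vertical
circle which misses the disks, oriented upwards. If $x_1,\dots,x_m$ are any
homology classes with $a_l\cdot x_k=\delta_{kl}$, then the $a_k$, the $x_k$,
$e$ and $w$ form a basis of $H_1(S_\pi;\Z)$. We say that a class
$\sigma\in H^1(S_\pi;\Z)$ has \emph{height} $h\geq1$ if
\[ \sigma(a_k)=h\ \text{ for all }k,\qquad\gcd(\sigma(e),\sigma(w),h)=1. \]
The second condition says that $\sigma$ is primitive on the classes
orthogonal to all $a_k$. So the height depends only on $\sigma$ and $a$.

A \emph{frame} is an orientation preserving homeomorphism
$\Phi:S_\pi\to S$ such that, after isotopy, $\delta$ crosses $\Phi(P)$
positively. Given a frame, we use it to identify $S$ with the model. A
multicurve in $S$ is \emph{good of height $h$} if it equals $a$ in some
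frame and $\tau$ has height $h$ in that frame.

Precomposing a frame with twists about curves of $P$ gives another frame.
The following version of Penner's construction \cite{Pen} provides more.

\begin{lemma}\label{lem:positive}
  Let $\Phi$ be a frame, and let $c\subset S_\pi$ be a multicurve which
  crosses $P$ positively and has no component disjoint from $P$. Let
  $\Phi'=\Phi\circ\prod_{\alpha\in P}D_\alpha^{N_\alpha}$. If all $N_\alpha$
  are large enough, then $\delta$ crosses $\Phi'(c)$ positively, and
  $\Phi'\circ D_c^{-1}$ is a frame.
\end{lemma}

\begin{proof}
  A positively crossing curve can only enter a pair of pants through
  certain cuffs and can only leave through the others. So all arcs of
  $\delta$ and of $c$ in a pair of pants join distinct cuffs, and are
  parallel to seams. We can therefore isotope $\delta$ and $c$ to meet
  only in annuli around the curves of $P$, where both consist of straight
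  arcs running from right to left. After enough twisting, the arcs of $c$
  advance further along the core than those of $\delta$. Then $\delta$
  crosses them positively.

  Since $c$ crosses $P$ positively, $D_c^{-1}(P)$ is the oriented
  resolution of $P$ with parallel copies of components of $c$. In the
  frame $\Phi'$, the curve $\delta$ crosses all of these positively.
\end{proof}

\begin{lemma}\label{lem:adjust}
  Let $a$ be good of height $h$. Let $\pi$ be any permutation, let
  $\sigma\in H^1(S_\pi;\Z)$ have height $h$, and let $n\geq1$. Then there
  is a frame $S_\pi\to S$ with the same curves $a_1,\dots,a_m$ in which
  $\tau\equiv\sigma\pmod n$.
\end{lemma}

\begin{proof}
  We first change the model. Start with any frame for $a$. Sliding the
  disks horizontally inside their annuli preserves $P$. So we may assume
  that from right to left they appear in the order prescribed by $\pi$.
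  Separate them by $2m$ vertical circles, oriented upwards. These cross
  $P$ positively, so by Lemma~\ref{lem:positive} we may assume that
  $\delta$ crosses them positively. Turning the picture clockwise through
  a right angle gives a frame $\Phi:S_\pi\to S$ with the same curves $a_k$.

  We may precompose $\Phi$ with $D_\alpha^{\pm1}$ for $\alpha\in P$. By
  Lemma~\ref{lem:positive} we may also precompose it with large powers of
  the $D_\alpha^n$ followed by $D_w^{-1}$, which acts on cohomology modulo
  $n$ as $D_w^{-1}$ does. None of this moves the $a_k$, and it can be
  repeated. A subsemigroup of a finite group is a subgroup. So it is
  enough to show that the group generated by $D_w$ and the $D_\alpha$ acts
  transitively on the classes of height $h$.

  Choose the $x_k$ orthogonal to $e$ and $w$, and use the coordinates
  $p=\sigma(e)$, $q=\sigma(w)$ and $t_k=\sigma(x_k)$. The twist $D_{a_k}$
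  adds $h$ to $t_k$, so we may regard the $t_k$ modulo $h$. The twists
  $D_e$ and $D_w$ generate $SL_2(\Z)$ acting on $(p,q)$, and fix the $t_k$.
  The horizontal circles just below and above $\Delta_k^+$ have classes
  $e'$ and $e'+a_k$, where $e'\equiv e$ modulo the $a_l$. The quotient
  $E_k$ of their twists acts on homology by
  \[ v\mapsto v+(e'\cdot v)a_k+(a_k\cdot v)(e'+a_k). \]
  So $E_k$ adds $h$ to $q$, adds $p$ to $t_k$, and fixes the other
  coordinates.

  Use $SL_2(\Z)$ to make $q=0$; then $p$ is prime to $h$. Apply $E_1$ and
  then $SL_2(\Z)$ to reach $(p,q)=(1,0)$. Powers of the $E_k$ now make
  every $t_k$ zero, and a power of $D_e$ restores $q=0$. Hence there is
  only one orbit.
\end{proof}

In the $i$-th band, draw two disjoint rising arcs $r_i$ and $l_i$ from
$\partial\Delta_i^+$ to $\partial\Delta^-_{\pi(i)}$, one going right and one
going left, so that together they go once around the band. We use the
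same picture in every band. These arcs miss $e$ and cross the middle
circle of the band once, positively. Closing up $l_i$ and the reverse of
$r_i$ along $a$ gives a loop homologous to $\pm e$ modulo the $a_k$. If
$\pi(k)=k$, we take $x_k$ to be the simple closed curve obtained by closing
up $r_k$.

\begin{lemma}\label{lem:start}
  For a suitable $\delta$ there is a good multicurve of even height.
\end{lemma}

\begin{proof}
  Take $S=S_{\mathrm{id}}$ and $\delta=w$. Then the identity is a frame,
  with $\tau(a_k)=0$ and with $\tau=1$ on every horizontal circle. Apply
  Lemma~\ref{lem:positive} to $c=\bigcup x_k$. A twist about the middle
  circle of the $k$-th band adds $1$ to $\tau(x_k)$. So we can arrange that
  all $\tau(x_k)$ equal the same large even number $h$. In the frame
  $\Phi'\circ D_c^{-1}$ we then have $\tau(a_k)=h$ and $\tau(e)=1$.
\end{proof}

\subsection{Moves}

Let $a$ be good of height $h$, and number the points of each
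$a_k\cap\delta$ by $\Z/h$, in their order along $a_k$. Let
$c=c_1\cup\dots\cup c_m$ be a multicurve which crosses $a$ positively and
is crossed positively by $\delta$. Consider an arc of $c$ between
consecutive crossings with $a$, say from $a_k$ to $a_l$. Extend it along
$a$ to a path which starts just before the point $0$ of $a_k$ and ends just
before the point $0$ of $a_l$. The intersection number of this path with
$\delta$, modulo $h$, is the \emph{delay} of the arc. Around a closed loop,
the delays add up to its value of $\tau$ modulo $h$.

We say that $c_j$ has \emph{itinerary}
$(k_0,\dots,k_{L-1};\,d_0,\dots,d_{L-1})$ if it crosses
$a_{k_0},\dots,a_{k_{L-1}}$ in this cyclic order, and the arc leaving the
$r$-th crossing has delay $d_r$.

\begin{prop}\label{prop:moves}
  Let $a$ be good of height $h$. In each case below, we can choose the
  numbering and a multicurve $c$ as above, with $\tau(c_j)$ independent of
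  $j$ and with the stated itineraries. Moreover $a'=D_a^N(c)$ is good, of
  height $h'=\tau(c_j)+LNh$, for infinitely many $N>0$.
  \begin{enumerate}[label=(\alph*)]
  \item \emph{Closing.} Given $\kappa\in\Z$, the itinerary of $c_j$ is
    $(j;\,2\kappa)$, and $h'\equiv2\kappa\pmod{2h}$.
  \item \emph{Mixing.} Given that $h$ is even and $\pi$ is a transposition,
    the itinerary of $c_j$ is
    $(j,\pi(j),j,\pi(j);\,0,0,\frac h2,\frac h2)$.
  \item \emph{Shifting.} The itinerary of $c_j$ is
    $(j,j,j,j;\,0,0,\varepsilon,\varepsilon)$, where $\varepsilon=\pm1$
    does not depend on $j$.
  \end{enumerate}
\end{prop}

\begin{proof}
  We work in the model $S_\pi$, where $\pi=\mathrm{id}$ in (a) and (c).

  {\bf Step 1: the curves.} In (a), let $b=\bigcup x_k$. In (b) and (c),
  form $b$ from all the arcs $r_i$ and $l_i$, sliding their endpoints along
  $a$ to match as follows. If $\pi(k)=k$, they form one curve $b_k=r_kl_k$.
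  If $\pi$ exchanges $k$ and $k'$, they form two curves $b'=r_kr_{k'}$ and
  $b''=l_kl_{k'}$. In all cases $b$ crosses $P$ positively and misses $e$.

  Put $c=D_b^{-1}(a)$. Its component $c_j$ follows $a_j$, making a full
  trip around a component of $b$ at each crossing. In (a) it crosses $a$
  once, and $c_j=a_j+x_j$ in homology. In (b) and (c) it makes two trips.
  These are $r_jl_j$ and $l_jr_j$ if $\pi(j)=j$, and they are
  $r_jr_{\pi(j)}$ and $l_jl_{\pi(j)}$ otherwise. Either way $c_j$ crosses
  $a$ four times, and runs in cyclic order along
  \begin{equation}\label{eq:word}
    r_j,\quad r_{\pi(j)},\quad l_j,\quad l_{\pi(j)}.
  \end{equation}
  In homology $c_j=a_j+2b_j$ if $\pi(j)=j$, and $c_j=a_j+b'+b''$ otherwise.

  {\bf Step 2: the phases.} We choose a class $\sigma$ of height $h$ for
  which $\sigma(c_j)$ does not depend on $j$.

  In (a), take $\sigma(e)=1$, $\sigma(w)=0$ and $\sigma(x_k)=2\kappa-h$, so
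  that $\sigma(c_j)=2\kappa$.

  In (c), take $\sigma(e)=1$ and $\sigma(w)=\sigma(x_k)=0$. All bands look
  the same, so $b_k=2x_k+\varepsilon e+na_k$ with $\varepsilon=\pm1$ and $n$
  independent of $k$. Hence $\sigma(c_j)$ is independent of $j$.

  In (b), take $\sigma(e)=h/2$ and $\sigma(w)=1$. If $\pi(k)=k$, then
  $b_k\equiv 2x_k\pm e$ modulo the $a_l$, and so
  $\sigma(c_k)\in4\sigma(x_k)+2h\Z$. Choose $\sigma(x_k)\in\frac h2\Z$ with
  $\sigma(c_k)=0$. For the exchanged pair, choose the classes $x_k,x_{k'}$
  with sum $b'$, so that $\sigma(b')$ can be prescribed freely. Since
  $b''\equiv b'\pm e\pm e$ modulo the $a_l$, we have
  $\sigma(c_k)=\sigma(c_{k'})\in2\sigma(b')+h\Z$. Choose
  $\sigma(b')\in\frac h2\Z$ so that these vanish as well.

  By Lemma~\ref{lem:adjust} there is a frame $\Phi$ in which
  $\tau\equiv\sigma\pmod{4h}$. By Lemma~\ref{lem:positive}, with exponents
  divisible by $4h$, we may also assume that $\delta$ crosses $b$
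  positively, and that this persists under further positive twists about
  the $a_k$.

  {\bf Step 3: equal lengths.} The numbers $\tau(c_j)$ are now congruent
  modulo $4h$. In (a), a twist about $a_k$ adds $h$ to $\tau(c_k)$. In (b)
  and (c) it adds $4h$ if $\pi(k)=k$. For an exchanged pair it adds $2h$ to
  both $\tau(c_k)$ and $\tau(c_{k'})$, which are equal because
  $c_k-c_{k'}=a_k-a_{k'}$ in homology. So after finitely many twists all
  $\tau(c_j)$ are equal, and still congruent to $\sigma(c_j)$ modulo $4h$.
  These twists change neither $\tau(e)$ nor the class of $\tau$ modulo $h$.

  For $N\geq0$, the map $\Phi\circ D_a^N\circ D_b^{-1}$ is a frame for
  $a'=D_a^N(c)$. By the choice of $N$ we can make $h'$ any large number
  congruent to $\sigma(c_j)$ modulo $4h$.

  {\bf Step 4: the delays.} In (a) the delay is $\tau(c_j)\equiv2\kappa$.
  In (c) the arc $r_k$ has delay $0$ and $l_k$ has delay $\varepsilon$, so
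  \eqref{eq:word} gives the itinerary.

  In (b), the delays of $l_i$ and $r_i$ differ by $h/2$. If $\pi(k)=k$,
  then $r_k$ has delay $\tau(x_k)\in\{0,h/2\}$. For the exchanged pair,
  number $a_{k'}\cap\delta$ so that $r_k$ has delay $0$; then $r_{k'}$ has
  delay $\tau(b')\in\{0,h/2\}$. So the delays along \eqref{eq:word} are
  $(u,v,u+\frac h2,v+\frac h2)$ with $u,v\in\{0,\frac h2\}$. This is a
  cyclic rotation of $(0,0,\frac h2,\frac h2)$, by an even number of places
  exactly when $u=v$. The parity is therefore the same for $c_k$ and
  $c_{k'}$. If it is odd, we exchange their names.

  {\bf Step 5: the new height.} Let $p$ and $q$ be the values of $\tau$ on
  $e$ and $w$ in the new frame. We need $\gcd(p,q,h')=1$. Since $b$ misses
  $e$, the number $p$ is independent of $N$, and
  $p\equiv\sigma(e)\pmod{4h}$. In (a) and (c), $p$ is thus prime to $4h$,
  and infinitely many of the available $h'$ are prime to $p$.

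  In (b) we have $p=\frac h2p'$ with $p'$ odd, and we choose $h'=4hN'$ with
  $N'$ prime to $p'$. On every component of $a$ and $b$ the class $\tau$
  vanishes modulo $h/2$, so $q\equiv1\pmod{h/2}$. A prime dividing $p$, $q$
  and $h'$ therefore does not divide $h/2$. It divides $p'$, so it is odd
  and divides $N'$. This is impossible.
\end{proof}

\section{Realising Multiplicity}\label{sec:realise}

We now iterate the moves of Proposition~\ref{prop:moves} to prove the
following.

\begin{thm}\label{thm:lower}
  For every $m\geq2$ there is a weakly mixing exchange $T$ of at most $4m$
  arcs of the circle which has spectral multiplicity at least $m$, and
  whose suspension has genus at most $m+1$.
\end{thm}

This completes the proof of our main theorems. Indeed, the suspension flow
of $T$ is ergodic and has multiplicity at least $m$. By
Theorem~\ref{thm:upper} the genus is exactly $m+1$, and both multiplicities
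are exactly $m$. This gives Theorem~\ref{thm:main} for $g\geq3$. For $g=2$
any ergodic flow will do, and these exist by \cite{KMS}. Cutting the circle
at a discontinuity turns $T$ into an exchange of at most $4m+1$ intervals,
which gives Theorem~\ref{thm:iet}.

\subsection{Periodic approximations}

We use the method of Katok and Stepin \cite{KS}. Let $a$ be good of height
$h$, and mark an origin on $\delta\setminus a$. Divide $\R/\Z$ into $mh$
equal arcs, and match them in order with the points of $a\cap\delta$. Let
$I(k,t)$ be the arc of the point $t\in\Z/h$ on $a_k$. We define $T_a$ to be
the map which translates $I(k,t)$ onto $I(k,t+1)$, and $U_a$ to be its
Koopman operator. The \emph{$k$-th tower} is $\bigcup_tI(k,t)$.

The suspension of $T_a$ is obtained by capping off a regular neighbourhood
of $a\cup\delta$, so its genus is at most $m+1$. Each cone point accounts
for at least two discontinuities of $T_a$. By \eqref{eq:euler}, there are at
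most $4m$ discontinuities.

Now let $a'=D_a^N(c)$ be as in Proposition~\ref{prop:moves}, with arcs
$I'(j,t)$ for $0\leq t<h'$. All limits and error terms below refer to
$N\to\infty$ with $a$ and $c$ fixed. For a component with itinerary
$(k_r;d_r)$, put $o_r=d_0+\dots+d_{r-1}$.

\begin{lemma}\label{lem:approx}
  We have $T_{a'}\to T_a$ in measure. For a suitable numbering of
  $a'\cap\delta$, and for all but $O(1)$ pairs $(j,t)$,
  \[ I'(j,t)\subset I(k_r,\,t-o_r),\qquad\text{where }r=\lfloor Lt/h'\rfloor. \]
\end{lemma}

\begin{proof}
  Choose thin annuli around the $a_k$ which miss the origin, and which $c$
  and $\delta$ cross in disjoint radial arcs. Each annulus contains $h$ arcs
  of $\delta$ and $L$ arcs of $c$. In $a'$ the latter spiral $N$ times
  forwards. So each radial arc of $\delta$ contains $LN$ points of $a'$,
  and only $O(1)$ points of $a'\cap\delta$ lie outside the annuli. The new
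  arcs belonging to one radial arc thus fill the corresponding old arc
  $I(k,t)$, up to $O(1)$ of them.

  Apart from $O(1)$ exceptions, the $i$-th point on a radial arc is followed
  along $a'$ by the $(i+O(1))$-th point on the next radial arc. This proves
  the convergence.

  The curve $a'_j$ consists of $L$ spirals with $Nh$ points each, separated
  by $O(1)$ points. Along a spiral, the difference between the new number
  of a point and the number of its radial arc is constant modulo $h$. From
  one spiral to the next, this constant increases by the delay. We start
  the numbering within $O(1)$ of the beginning of the first spiral, so that
  the first constant is $0$.
\end{proof}

\subsection{Balanced functions}

Let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\C^m$. A
function $f=(f_1,\dots,f_m):\R/\Z\to\C^m$ which is constant on each
$I(k,t)$ can be written uniquely as
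\[ f|_{I(k,t)}=\sum_{\zeta^h=1}\zeta^t\,F_\zeta\mathbf e_k \]
with $m\times m$ matrices $F_\zeta$. Then
\[ \langle U_a^nf_i,f_j\rangle
   =\frac1m\sum_\zeta\zeta^n\,(F_\zeta F_\zeta^*)_{ij}. \]
We call $f$ \emph{balanced} if every $F_\zeta$ is a scalar multiple of a
unitary matrix. In that case $f_1,\dots,f_m$ satisfy \eqref{eq:mult}. We
call $f$ \emph{odd} if $h$ is even and $U_a^{h/2}f=-f$; that is, if
$F_\zeta=0$ unless $\zeta^{h/2}=-1$. Neither property depends on the
numbering.

The signs $1,1,1,-1$ in the next proof are those of a Golay sequence
\cite{Gol}. Related cancellations underlie the Rudin--Shapiro type examples
of \cite{MN}.

\begin{lemma}\label{lem:balanced}
  Let $f$ be balanced for $a$, and let $\eta>0$. For all large $N$ there is
  a function $f'$ which is balanced for $a'$ and has the following
  properties.
  \begin{enumerate}[label=(\roman*)]
  \item For a mixing or shifting move with $f$ odd, $\|f'-f\|<\eta$ and
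    $\|U_{a'}^{h/2}f'+f'\|<\eta$.
  \item For a closing move, $f'$ is odd and
    $\|f'-f\|<4\|U_a^\kappa f+f\|+\eta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\Pi$ be the matrix of the transposition for a mixing move, and the
  identity otherwise. The class of $h'$ modulo $h$ does not depend on $N$.
  So for each $\zeta$ with $\zeta^h=1$ we can fix $\phi_\zeta\in\R$ with
  $\zeta^{h'}=e^{i\phi_\zeta}$. Then $\zeta'=\zeta e^{-i\phi_\zeta/h'}$ is an
  $h'$-th root of unity. Define a matrix valued function on $[0,1)$ by
  \[ M_\zeta(s)=e^{i\phi_\zeta s}\,\zeta^{-o_r}\,\Pi^r,
     \qquad r=\lfloor Ls\rfloor. \]
  By Lemma~\ref{lem:approx}, for all but $O(1)$ pairs $(j,t)$,
  \[ f|_{I'(j,t)}=\sum_\zeta(\zeta')^t\,F_\zeta M_\zeta(t/h')\,\mathbf e_j. \]
  We define $f'$ by the same formula, with each $M_\zeta$ replaced by a
  trigonometric polynomial $R_\zeta$ which does not depend on $N$. The
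  frequencies $\zeta'e^{2\pi i\nu/h'}$ that occur in $f'$ are distinct for
  large $N$, and their coefficients are $F_\zeta\widehat R_\zeta(\nu)$. So
  $f'$ is balanced if every Fourier coefficient $\widehat R_\zeta(\nu)$ with
  $F_\zeta\neq0$ is a multiple of a unitary matrix. Terms with different
  $\zeta$ are asymptotically orthogonal. Hence, in the Hilbert--Schmidt
  norm,
  \begin{equation}\label{eq:error}
    \|f'-f\|^2\longrightarrow
    \frac1m\sum_\zeta\int_0^1\|F_\zeta(M_\zeta(s)-R_\zeta(s))\|^2\,ds.
  \end{equation}

  For (i), let $R_\zeta$ be a long partial sum of the Fourier series of
  $M_\zeta$, so that \eqref{eq:error} is small. For a shifting move
  $M_\zeta$ is scalar, so $f'$ is balanced. For a mixing move $h$ divides
  $h'$, and we take $\phi_\zeta=0$. Only $\zeta$ with $\zeta^{h/2}=-1$
  matter, and for these $M_\zeta$ takes the values $I,\Pi,I,-\Pi$ on the
  four quarters of $[0,1)$. Its $\nu$-th Fourier coefficient is a scalar
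  multiple of
  \[ (1+u^2)I+u(1-u^2)\Pi,\qquad u=(-i)^\nu. \]
  This equals $2I$ if $u^2=1$ and $2u\Pi$ if $u^2=-1$. So $f'$ is again
  balanced. In both cases every frequency of $f'$ is within $O(1/h')$ of
  some $\zeta$ with $\zeta^{h/2}=-1$. Hence $\|U_{a'}^{h/2}f'+f'\|\to0$.

  For (ii), write $-\zeta^\kappa=e^{i\psi}$ with $|\psi|\leq\pi$, and take
  $\phi_\zeta=2\psi$ and $R_\zeta=I$. Since $h'/2\equiv\kappa\pmod h$, we get
  $(\zeta')^{h'/2}=\zeta^\kappa e^{-i\psi}=-1$. So $f'$ is odd and balanced.
  Moreover $|e^{2i\psi s}-1|\leq2|\psi|\leq4|\zeta^\kappa+1|$ for
  $s\in[0,1]$, so the limit in \eqref{eq:error} is at most
  $16\|U_a^\kappa f+f\|^2$.
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
  {\bf Step 1: the sequence.} Start with the multicurve of
  Lemma~\ref{lem:start}. Let $f$ have $F_\zeta=I$ for $\zeta=e^{2\pi i/h}$,
  and $F_\zeta=0$ otherwise. This function is odd and balanced, and has
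  norm $1$.

  A \emph{round} consists of mixing moves for the transpositions
  $(1\,2),\dots,(m-1\ m)$, and then a shifting move. Each of these $m$ moves
  is followed immediately by a closing move, in which $\kappa$ is half the
  height before that move. By Lemma~\ref{lem:balanced}, each such pair of
  moves replaces an odd balanced function by an odd balanced function as
  close to it as we like. In particular the height is even again, and we
  can continue.

  Repeating rounds forever gives maps $T_n$, with Koopman operators $U_n$
  and heights $h_n\to\infty$, and balanced functions $f^{(n)}$. We take the
  exponents $N$ so large that the following hold.
  \begin{itemize}
  \item The $f^{(n)}$ converge in $L^2$ to some $f\neq0$.
  \item The $T_n$ converge in measure to a measure preserving automorphism
    $T$, with Koopman operator $U$, and for every $\varphi\in L^2$
    \begin{equation}\label{eq:fast}
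      \max_{|t|\leq h_n}\|U^t\varphi-U_n^t\varphi\|\longrightarrow0 .
    \end{equation}
  \item The errors in Steps 4 and 5 which tend to $0$ with $1/N$ are at most
    $1/n$ in the $n$-th move.
  \end{itemize}
  The second condition can be met because the automorphisms form a Polish
  group, and by Lemma~\ref{lem:approx} each $T_{n+1}$ can be taken
  arbitrarily close to $T_n$. It suffices to check \eqref{eq:fast} on a
  countable dense set of $\varphi$.

  {\bf Step 2: the genus.} Each $T_n$ exchanges at most $4m$ arcs. Along a
  subsequence the combinatorics is constant, and the arcs and translations
  converge. So $T$ exchanges at most $4m$ arcs. The genus of a suspension
  is that of an annulus with one band attached for each arc. Passing to the
  limit only deletes the bands whose widths tend to $0$. Hence the genus
  remains at most $m+1$.

  {\bf Step 3: multiplicity.} For each fixed $t$, the matrix
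  $\langle U_n^tf_i^{(n)},f_j^{(n)}\rangle$ is scalar, and it converges to
  $\langle U^tf_i,f_j\rangle$. So $f_1,\dots,f_m$ satisfy \eqref{eq:mult}.
  They have equal norms, so they are all nonzero.

  {\bf Step 4: ergodicity.} Let $\varphi$ be continuous with integral $0$.
  Let $v_n\in\C^m$ list its averages over the towers of $T_n$; the entries
  of $v_n$ sum to $0$. By Lemma~\ref{lem:approx}, a mixing move replaces
  $v_n$ by $\frac12(I+\Pi)v_n$, and the other moves preserve it. This holds
  up to an error bounded by the oscillation of $\varphi$ on arcs of length
  $1/h_n$, plus $O(1/N)\|\varphi\|_\infty$.

  The maps $\frac12(I+\Pi)$ are orthogonal projections, and only the
  constant vectors are fixed by all the projections in a round. So their
  product is a strict contraction on vectors with sum $0$. The errors tend
  to $0$, and hence $v_n\to0$. It follows that
  $h_n^{-1}\sum_{t<h_n}U_n^t\varphi\to0$ uniformly. By \eqref{eq:fast} the
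  corresponding averages for $U$ tend to $0$ in $L^2$. By the mean ergodic
  theorem, $T$ is ergodic.

  {\bf Step 5: weak mixing.} Suppose the move from $T_n$ to $T_{n+1}$ is a
  shifting move, and let $t_n$ be a multiple of $h_n$ nearest to
  $h_{n+1}/4$. Outside a set of measure $O(1/N)$, the map $T_{n+1}^{t_n}$
  carries each of the four spirals of a tower to the next one. By
  Lemma~\ref{lem:approx} it takes points of $I(k,t)$ to $I(k,t-d_r)$. Here
  $d_r=0$ on half of $I(k,t)$ and $d_r=\varepsilon$ on the other half, up to
  $O(1/N)$. So for $\varphi,\psi$ constant on the arcs $I(k,t)$,
  \[ \left|\langle U_{n+1}^{t_n}\varphi,\psi\rangle
     -\tfrac12\langle\varphi+U_n^{-\varepsilon}\varphi,\psi\rangle\right|
     \leq O(1/N)\,\|\varphi\|\,\|\psi\|. \]
  The lengths of these arcs tend to $0$. Together with \eqref{eq:fast}, this
  shows that $\frac12(I+U^{-\varepsilon})$ is a weak limit of powers of $U$
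  for some $\varepsilon=\pm1$. Every eigenvalue $\lambda$ of $U$ therefore
  satisfies $|1+\lambda^{-\varepsilon}|=2$, so $\lambda=1$. As $T$ is
  ergodic, it is weakly mixing.
\end{proof}

\end{document}
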